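\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\holim}{\operatorname{holim}}
\newcommand{\DQ}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Localizing ideals of sheaves]{Localizing ideals of sheaves and Brown representability for the dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the category of sheaves on the Hilbert cube has a proper class of localizing tensor ideals, and so does the derived category of a suitable countable commutative ring. On a finite-dimensional separable metrizable space, by contrast, all such ideals come from locally closed subsets. Assuming infinitely many measurable cardinals, we also construct a surjection $f$ of profinite sets such that the kernel of $f^!$ is a well generated category violating Brown representability for the dual.
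\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Schn\"urer and Soergel \cite{SS} prove base change, the projection formula and Verdier duality for separated locally proper maps. For unbounded complexes they assume finite cohomological dimension. They point out in \cite[8.4]{SS} that $f^!$ can also be obtained from Neeman's Brown representability theorem for well generated categories \cite{Nbook}. That theorem yields many more adjoints than those attached to maps of spaces, since it attaches a localization to every set of objects. Two basic questions arise. Are the localizations compatible with the tensor product governed by geometry, or at least by a set of data? And is there a companion theorem which yields left adjoints?

We answer both questions in the negative, the first in ZFC (Theorem~\ref{t:class}) and the second under a large cardinal hypothesis (Theorem~\ref{t:brown}). Throughout, $k$ is a field and $D(X)$ is the unbounded derived category of sheaves of $k$-vector spaces on $X$. The results concern three settings.

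\medskip\noindent\emph{Commutative rings.}
For a commutative noetherian ring $R$ the localizing subcategories of $D(R)$ correspond to the subsets of $\operatorname{Spec}R$ by \cite{Nchrom}. For an arbitrary commutative ring the kernels of the functors $C\otimes-$ still form a set \cite{IK}, in analogy with Ohkawa's theorem for spectra \cite{Oh}. There can be many such kernels even if $\operatorname{Spec}R$ is a point \cite{Nodd,DP}, and not every localizing subcategory is one of them \cite{St}. The question whether all localizing subcategories form a set, or at least the cohomological Bousfield classes do, goes back to \cite{Ho,HP}; see also \cite{DP,IK,CGR,BS}. To our knowledge it was open for commutative rings. We show in \ref{t:class} that for some countable commutative ring neither collection is a set, and that the lattice of localizing subcategories is not distributive. In fact, by \ref{t:embed} the localizing subcategories for any algebra of countable dimension embed into those for a commutative one.

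\medskip\noindent\emph{Sheaves.}
If $X$ is separable, metrizable and finite-dimensional, every localizing ideal of $D(X)$ is generated by constant sheaves on locally closed subsets, extended by zero (Theorem~\ref{t:finite}). In infinite dimension proper base change fails for $D(X)$, and one uses instead the category $\Shv(X)$ of sheaves with values in $D(k)$; see \cite[6.5.4]{HTT} and \cite{Vo}. For the Hilbert cube and $k=\DQ$, Theorems \ref{t:embed} and \ref{t:class} apply to this category as well. This contrasts with Aoki's description of smashing ideals by open subsets \cite{Asm}.

\medskip\noindent\emph{Brown representability for the dual.}
A triangulated category with products has this property if every product-preserving homological functor to abelian groups is of the form $\Hom(N,-)$. It holds for compactly generated categories \cite{Ndual,Kr} and for many derived categories \cite{Mo}. Whether it holds for all well generated categories has, to our knowledge, been open since \cite{Nbook}. Theorem~\ref{t:brown} gives a counterexample if there are infinitely many measurable cardinals, in particular under Vop\v{e}nka's principle. The category is the kernel of the functor $f^!$ of \cite[8.3]{SS} for a surjection $f$ of compact Hausdorff spaces.

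\medskip
The central construction is \ref{t:factor}, which writes a multiple of the diagonal bimodule of an algebra as a tensor product over a commutative ring. The modules of Section~\ref{s:large} and of \ref{d:box} are built with the Erd\H{o}s--Hajnal diagonalization and with Shelah's black box, both familiar from the theory of almost free modules \cite{EM}. The map $f$ and the counting argument in \ref{p:nonzero} are modelled on the non-descendable ring maps of Aoki \cite{Apro} and Zelich \cite{Ze}. We do not know whether \ref{t:brown} has a counterpart in ZFC, and we do not settle the first question for spectra.

\section{Finite-dimensional spaces}

\begin{para}
A \textbf{localizing subcategory} is a full triangulated subcategory closed under coproducts, and hence under direct summands. We write $\Loc(\mathcal S)$ for the one generated by $\mathcal S$. A \textbf{localizing ideal} is in addition closed under tensoring with arbitrary objects. For a commutative ring $R$, every localizing subcategory of $D(R)$ is an ideal. For $Z\subset X$ locally closed, $k_Z$ denotes the extension by zero of the constant sheaf on $Z$. General facts used below are collected in Sections \ref{s:remcat} and \ref{s:remtop}.
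\end{para}

\begin{theorem}[\textbf{Ideals in finite dimension}]\label{t:finite}
Let $X$ be a separable metrizable space of dimension $n<\infty$. Every localizing ideal $\cL\subset D(X)$ is generated, as a localizing subcategory, by the sheaves $k_Z$ which it contains.
\end{theorem}

\begin{proof}
Let $F\in\cL$, let $U$ be open and let $s\colon k_U\to F$ be a morphism. The set $Z\subset U$ of points where the germ of $s$ is nonzero is closed in $U$. We first claim that $k_Z\in\cL$.

Complete $s\otimes k_Z$ to a triangle $E\xrightarrow{\varphi}k_Z\to F\otimes k_Z$. Since $k$ is a field, $\varphi$ is zero on all stalks. So $\varphi^{\otimes(n+2)}\colon E^{\otimes(n+2)}\to k_Z$ is a composition of $n+2$ morphisms which vanish on cohomology sheaves. It is zero by \ref{l:ghost} and \ref{r:dim}. Hence $k_Z$ is a summand of its cone. This cone is an iterated extension of the objects $E^{\otimes i}\otimes F\otimes k_Z$, which proves the claim.

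Let $\cL_0\subset\cL$ be the localizing subcategory generated by all $k_Z\in\cL$. We prove $\cL_0=\cL$ by induction on $n$, starting with the empty space. By \ref{r:loc} it suffices to show that every $F\in\cL\cap\cL_0^\perp$ vanishes, and hence that every morphism $s\colon k_U\to F$ to such an object is zero. With $Z$ as above put $V=U\setminus Z$. Since $k_Z\in\cL_0$, it suffices to show that $s|_V=0$.

The section $s|_V$ is locally zero. By \ref{r:dim} there is a locally finite closed covering $(C_i)$ of $V$ such that $s$ vanishes near each $C_i$, and such that the $C_i$ are disjoint outside a closed subset $B\subset V$ of dimension $<n$. On $V$ consider the triangle
\[
E'\to F|_V\to\bigoplus_i F|_V\otimes k_{C_i}.
\]
The sum is locally finite, so it is also a product, and $s|_V$ lifts to $E'$.

The stalks of $E'$ vanish outside $B$. Its extension by zero to $X$ is a tensor multiple of $F$ and so lies in $\cL$. By the projection formula, the complexes on $B$ whose extension by zero lies in $\cL$ form a localizing ideal of $D(B)$. Induction therefore shows that the extension of $E'$ lies in $\cL_0$. Thus $s|_V\colon k_V\to F$ factors through $\cL_0$ and is zero.
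\end{proof}

\section{Factoring the diagonal bimodule}

\begin{theorem}[\textbf{Factorization of the diagonal}]\label{t:factor}
Let $\Lambda$ be a $k$-algebra of countable dimension. There are a commutative $k$-algebra $R$ and $R$-modules $G$, $H$, $K$, with an $R$-linear left action of $\Lambda$ on $G$ and an $R$-linear right action on $H$, such that $G$ is flat, $K\neq0$, and
\[
G\otimes_RH\cong\Lambda\otimes_kK
\]
compatibly with the action of $R$ and both actions of $\Lambda$.

All these data can be graded by even integers, with $\Lambda$ in degree zero. Moreover $R$ is the union of an increasing sequence of finite-dimensional graded subalgebras $R_n$, each spanned by $1$ and elements of degree $\geq4$.
\end{theorem}

\begin{para}
In particular $R$ has countable dimension and a single prime ideal.
\end{para}

\begin{proof}
We construct increasing sequences $R_n$, $G_n$, $H_n$ together with homomorphisms of $\Lambda$-bimodules
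\[
b_n\colon G_n\otimes_{R_n}H_n\to\Lambda .
\]
Here $R_n$ is finite-dimensional, and $G_n$ and $H_n$ are $R_n$-modules of countable dimension with a left and a right action of $\Lambda$ respectively. We start with $R_0=k$ and $G_0=H_0=0$. Put
\[
K_n=\Hom_k(R_n,k),\qquad \Pi_n=\Hom_k(R_n,\Lambda)=\Lambda\otimes_kK_n .
\]
Define an $R_n$-linear bimodule map $\beta_n\colon G_n\otimes_{R_n}H_n\to\Pi_n$ by $\beta_n(t)(r)=b_n(rt)$.

Given the data for $n$, choose a finitely generated $R_n$-submodule $A_n\subset G_n$. Let
\[
R_{n+1}=R_n\oplus A_n
\]
be the trivial square-zero extension. For $a\in A_n$ write $\bar a$ for the corresponding element of $R_{n+1}$. As $R_n$-modules with an action of $\Lambda$ put
\[
G_{n+1}=G_n\oplus(\Lambda\otimes_kR_n),\qquad H_{n+1}=H_n\oplus\Pi_n .
\]
Let $g\in G_n$, $h\in H_n$, $\pi\in\Pi_n$, $\lambda\in\Lambda$ and $r\in R_n$. The formulas
\[
\bar a\,g=0,\qquad \bar a\,(\lambda\otimes r)=\lambda ra,\qquad
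\bar a\,h=\beta_n(a\otimes h),\qquad \bar a\,\pi=0
\]
define operators which commute with $R_n$ and $\Lambda$. They depend $R_n$-linearly on $a$, and the product of any two of them is zero. So we obtain $R_{n+1}$-modules. Define $b_{n+1}$ by
\begin{align*}
b_{n+1}(g\otimes h)&=b_n(g\otimes h), & b_{n+1}(g\otimes\pi)&=0,\\
b_{n+1}((\lambda\otimes r)\otimes h)&=0, & b_{n+1}((\lambda\otimes r)\otimes\pi)&=\lambda\pi(r).
\end{align*}
This pairing respects both actions of $\Lambda$ and is balanced over $R_n$. It is also balanced for $\bar a$. Indeed, on the pair $(\lambda\otimes r,h)$ both ways of applying $\bar a$ give $\lambda\,b_n(ra\otimes h)$, and on the other three kinds of pairs both give zero.

The retraction $R_{n+1}\to R_n$ induces inclusions $K_n\subset K_{n+1}$ and $\Pi_n\subset\Pi_{n+1}$. Since $\bar a$ kills $G_n$, the map $\beta_{n+1}$ is compatible with $\beta_n$. Put $g_n=1\otimes1\in G_{n+1}$. For $a\in A_n$ the definitions give
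\begin{equation}\label{e:three}
a=\bar a\,g_n,\qquad
a\otimes h=g_n\otimes\beta_n(a\otimes h),\qquad
\beta_{n+1}(g_n\otimes\pi)=\pi ,
\end{equation}
where the second equation holds in $G_{n+1}\otimes_{R_{n+1}}H_{n+1}$.

Enumerate a $k$-basis of each $G_m$. Take for $A_n$ the submodule generated by the first $n$ basis vectors of each $G_m$ with $m\leq n$. Let $R$, $G$, $H$, $K$ be the unions of our sequences. Every finite subset of $G$ then lies in $A_n$ for all large $n$. We have $K\supset K_0\neq0$, and the $\beta_n$ define an $R$-linear bimodule map
\[
\beta\colon G\otimes_RH\to\Lambda\otimes_kK .
\]
It is injective by the second equation in \eqref{e:three} and surjective by the third.

Suppose $\sum r_ia_i=0$ in $G$. For large $n$ we have $r_i\in R_n$ and $a_i\in A_n$. Then $a_i=\bar a_ig_n$ and $\sum r_i\bar a_i=0$ in $R$. So $G$ is flat by the equational criterion.

For the grading use homogeneous bases. In the $n$-th step choose an even number $N$ such that $\deg a+N\geq4$ for all nonzero homogeneous $a\in A_n$. Give $\bar a$ this degree, give $g_n$ the degree $-N$, and raise the degrees in the summand $\Pi_n\subset H_{n+1}$ by $N$. All formulas above are then homogeneous.
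\end{proof}

\section{Large modules over a free algebra}\label{s:large}

\begin{para}\label{r:filt}
A \textbf{filtration} of a module $E$ is a well-ordered chain $(E_\alpha)$ of submodules from $0$ to $E$ which is continuous at limit ordinals. Its \textbf{layers} are the quotients $E_{\alpha+1}/E_\alpha$. We call $E$ \textbf{$S$-filtered} if it has a filtration whose layers are zero or isomorphic to $S$.

A $k[t]$-module is \textbf{$\aleph_1$-free} if it is torsion-free and its submodules of finite rank are finitely generated. This property passes to submodules. A module $E$ with a filtration by $\aleph_1$-free layers is $\aleph_1$-free. To see this, let $N\subset E_\alpha$ have finite rank and use induction on $\alpha$. The successor case is clear. If $\alpha$ is a limit, then $N\subset E_\gamma$ for some $\gamma<\alpha$, because all $E/E_\gamma$ are torsion-free.
\end{para}

\begin{lemma}\label{l:jonsson}
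Let $\mu>|k|+\aleph_0$ be a strong limit cardinal of cofinality $\omega$, and put $\kappa=2^\mu$. There is an $\aleph_1$-free $k[t]$-module $S$ with $\dim_kS=\kappa$ which is not the union of a chain of proper submodules with $\aleph_1$-free quotients.
\end{lemma}

\begin{proof}
We have $\mu^{\aleph_0}=\kappa=\kappa^\mu$. Enumerate as $(B_\xi,\gamma_\xi)_{\xi<\kappa}$ all pairs consisting of a subset of $\kappa$ of cardinality $\mu$ and an element of $\kappa$.

We choose recursively countably infinite sets $a_\xi\subset B_\xi$ with pairwise finite intersections. This is possible for the following reason. Identifying $B_\xi$ with the tree $\mu^{<\omega}$, its branches give $\kappa$ countable subsets with pairwise finite intersections. Each earlier $a_\zeta$ has infinite intersection with at most $2^{\aleph_0}$ of them, and $|\xi|\cdot2^{\aleph_0}<\kappa$. Enumerate $a_\xi$ without repetitions as $(a_\xi(n))_{n\geq0}$.

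Fix a power series $c=\sum c_nt^n\in k[[t]]$ which is not a rational function. Let $S$ have generators $u_\gamma$ and $y_{\xi,n}$, for $\gamma,\xi<\kappa$ and $n\geq0$, and relations
\[
y_{\xi,n}=t\,y_{\xi,n+1}+u_{a_\xi(n)}+c_nu_{\gamma_\xi}.
\]
For a finite set $J\subset\kappa$ define $S_J$ in the same way, with all $u_\gamma$ but only with $\xi\in J$. Then $S_J$ embeds into $S$, and the quotient is a direct sum of copies of $k[t,t^{-1}]$. So $\dim_kS=\kappa$, and every submodule of finite rank lies in some $S_J$.

Each $S_J$ is free. Indeed, choose $N$ such that the elements $a_\xi(n)$ with $\xi\in J$ and $n\geq N$ differ from each other and from all $\gamma_\xi$ with $\xi\in J$. Then the relations with $n\geq N$ eliminate the generators $u_{a_\xi(n)}$, and those with $n<N$ eliminate the generators $y_{\xi,n}$. Hence $S$ is $\aleph_1$-free.

Now let $\bar S$ be an $\aleph_1$-free quotient of $S$ in which $u_\gamma$ vanishes for all $\gamma$ in a set $B$ of cardinality $\mu$. We claim that $\bar S=0$. Given any $\gamma<\kappa$, choose $\xi$ with $(B_\xi,\gamma_\xi)=(B,\gamma)$. The submodule of $\bar S$ generated by $u_\gamma$ and all $y_{\xi,n}$ has rank at most two, so it is free of finite rank. In its $t$-adic completion we have $y_{\xi,0}=c\,u_\gamma$. Comparing coordinates gives $u_\gamma=0$, as $c$ is not rational. So all $u_\gamma$ vanish. For each $\xi$ the $y_{\xi,n}$ now generate a $t$-divisible submodule of rank at most one, which must be zero. This proves the claim.

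Consequently every proper submodule with $\aleph_1$-free quotient contains fewer than $\mu$ of the $u_\gamma$. The union of a chain of such submodules contains at most $\mu$ of them, and $\mu<\kappa$.
\end{proof}

\begin{para}\label{r:brick}
Let $\Lambda_0$ be the free associative $k$-algebra on $t,p_1,p_2,\dots$. Every infinite-dimensional vector space has finitely many subspaces such that the only endomorphisms preserving all of them are the scalars. This theorem goes back to Corner and Shelah, and four subspaces suffice by \cite{GM}. Choose such subspaces of the module $S$ from \ref{l:jonsson}. Let the first $p_i$ act as projections onto them and the others as zero. This makes $S$ a right $\Lambda_0$-module with $\operatorname{End}_{\Lambda_0}(S)=k$.
\end{para}

\begin{proposition}\label{p:wide}
The class of $S$-filtered $\Lambda_0$-modules is closed under kernels, cokernels, extensions and direct sums.
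\end{proposition}

\begin{proof}
The last two operations are clear. First consider a nonzero map $g\colon S\to E$ to an $S$-filtered module. Let $\alpha$ be minimal with $g(S)\subset E_\alpha$. If $\alpha$ were a limit, the $g^{-1}(E_\gamma)$ with $\gamma<\alpha$ would form a chain of proper submodules with union $S$. Their quotients are $\aleph_1$-free by \ref{r:filt}, contrary to \ref{l:jonsson}. So $\alpha=\gamma+1$. The induced map $S\to E_\alpha/E_\gamma$ is nonzero and hence an isomorphism. It follows that $g$ is injective. In the induced filtration of $E/g(S)$ one layer becomes zero and all others are unchanged.

Now let $h\colon E'\to E$ be a map of $S$-filtered modules and put $I_\delta=h(E'_\delta)$. We claim that each layer of $E$ is either unchanged or becomes zero in $E/I_\delta$. This property passes to limit ordinals. For the step from $\delta$ to $\delta+1$, the map $E'_{\delta+1}/E'_\delta\to E/I_\delta$ is either zero or covered by the first paragraph. This proves the claim, so the cokernel of $h$ is $S$-filtered.

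The layers of the filtration $(\ker h\cap E'_\delta)$ are the kernels of the maps $E'_{\delta+1}/E'_\delta\to E/I_\delta$. Each of these maps is zero or injective, so $\ker h$ is $S$-filtered as well.
\end{proof}

\begin{theorem}[\textbf{The free algebra}]\label{t:free}
The subcategories $\Loc(S)\subset D(\Lambda_0)$ obtained from different cardinals $\mu$ are different.
\end{theorem}

\begin{proof}
By \ref{p:wide} the complexes with $S$-filtered cohomology form a localizing subcategory. Hence $2^\mu$ is the least dimension of a nonzero module in $\Loc(S)$. Different strong limit cardinals $\mu$ have different powers $2^\mu$.
\end{proof}

\section{Commutative rings and the Hilbert cube}

\begin{theorem}[\textbf{Embedding theorem}]\label{t:embed}
Let $\Lambda$ be a $k$-algebra of countable dimension and $D(\Lambda)$ its derived category of right modules. Let $\cT$ be one of the following:
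\begin{enumerate}
\item[(a)] the category $D(R)$, with $R$ as in \ref{t:factor};
\item[(b)] the homotopy category of $\Shv([0,1]^{\mathbb N})$, if $k=\DQ$.
\end{enumerate}
There are coproduct-preserving triangulated functors $\Theta\colon D(\Lambda)\to\cT$ and $\Psi\colon\cT\to D(\Lambda)$ with the following property. For a localizing subcategory $\cL\subset D(\Lambda)$, let $\tilde\cL\subset\cT$ be the localizing ideal generated by $\Theta(\cL)$. Then
\[
\Psi(\tilde\cL)\subset\cL\qquad\text{and}\qquad\Theta^{-1}(\tilde\cL)=\cL .
\]
Moreover every $N\in D(\Lambda)$ is a summand of $\Psi\Theta N$.
\end{theorem}

\begin{proof}
We construct the functors so that
\begin{equation}\label{e:key}
\Psi(C\otimes\Theta N)\cong N\otimes_kV_C
\end{equation}
for all $C\in\cT$, where $V_C$ is a complex of vector spaces and $V_C=K$ for the unit object. The right-hand side is a sum of shifts of $N$. Since $\tilde\cL$ is generated as a localizing subcategory by the $C\otimes\Theta N$ with $N\in\cL$, we get $\Psi(\tilde\cL)\subset\cL$. The summand $K_0=k$ of $K$ makes $N$ a summand of $\Psi\Theta N$. So $\Theta N\in\tilde\cL$ implies $N\in\cL$.

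(a) Forget the grading and put $\Theta N=N\otimes^{\mathrm L}_\Lambda G$ and $\Psi C=C\otimes^{\mathrm L}_RH$. If $N$ is semi-free, then $N\otimes_\Lambda G$ is h-flat over $R$, because $G$ is flat. Therefore
\begin{equation}\label{e:ring}
(N\otimes^{\mathrm L}_\Lambda G)\otimes^{\mathrm L}_RH
\cong N\otimes_\Lambda(G\otimes_RH)\cong N\otimes_kK
\end{equation}
as complexes of modules over $\Lambda\otimes_kR$. This gives \eqref{e:key} with $V_C=C\otimes^{\mathrm L}_RK$.

(b) Use the grading as a cohomological degree. Then $R$ is a commutative dg algebra and $G$, $H$, $K$ are dg modules, all with zero differential. By the graded form of Lazard's theorem $G$ is a filtered colimit of graded free modules. So \eqref{e:ring} also holds for dg modules.

By \ref{l:realize} there is a compact metrizable space $X$ with $\Gamma(X;\DQ)\simeq R$ as commutative algebras. By \ref{r:shv} we get a symmetric monoidal colimit-preserving functor $F$ from dg $R$-modules to $\Shv(X)$ with $\Gamma\circ F\cong\operatorname{id}$. Choose a closed embedding $i\colon X\to[0,1]^{\mathbb N}$ and put
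\[
\Theta N=i_*F(N\otimes^{\mathrm L}_\Lambda G),\qquad
\Psi C=\Gamma(X;\,i^*C\otimes FH),
\]
with $\Lambda$ acting on $\Psi C$ through $H$. Using $i^*i_*\cong\operatorname{id}$ and \eqref{e:ring} we find
\[
\Psi(C\otimes\Theta N)\cong\Gamma(X;\,i^*C\otimes F(N\otimes_\DQ K))
\cong N\otimes_\DQ\Gamma(X;\,i^*C\otimes FK).
\]
The last step holds because all functors involved are $\DQ$-linear and preserve colimits. This is \eqref{e:key}.
\end{proof}

\begin{para}
The \textbf{cohomological Bousfield class} of an object $C$ is the class ${}^\perp C$ of all $N$ with $\Hom(N,C[j])=0$ for all $j$.
\end{para}

\begin{theorem}[\textbf{A proper class of localizing ideals}]\label{t:class}
For every field $k$ there is a commutative $k$-algebra $R$ of countable dimension such that $\cT=D(R)$ has the following properties.
\begin{enumerate}
\item[(a)] The localizing ideals generated by a single object form a proper class.
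\item[(b)] The cohomological Bousfield classes form a proper class.
\item[(c)] The lattice of localizing ideals is not distributive.
\end{enumerate}
Assertions {\rm(a)} and {\rm(c)} also hold for $\Shv([0,1]^{\mathbb N})$ with $k=\DQ$.
\end{theorem}

\begin{proof}
Apply \ref{t:embed} to $\Lambda=\Lambda_0\times T$, where $T$ is the algebra of upper triangular $2\times2$ matrices. The map $\cL\mapsto\tilde\cL$ is injective, and it takes $\Loc(S)$ to the ideal generated by $\Theta S$. So (a) follows from \ref{t:free}.

In $D(R)$ each of these ideals is an intersection of cohomological Bousfield classes by \ref{r:loc}. If the latter formed a set, so would their intersections. This proves (b).

The algebra $T$ has three indecomposable modules $N_1,N_2,N_3$, and they form a short exact sequence. Each has endomorphism ring $k$ and no self-extensions. So $\cL_i=\Loc(N_i)$ consists of the sums of shifts of $N_i$, and $\cL_i\cap\cL_j=0$ for $i\neq j$. The exact sequence gives
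\[
\tilde\cL_1\cap(\tilde\cL_2\vee\tilde\cL_3)=\tilde\cL_1 ,
\]
and $\Psi$ does not vanish on this ideal. But $\Psi$ vanishes on $\tilde\cL_1\cap\tilde\cL_2$ and on $\tilde\cL_1\cap\tilde\cL_3$. It therefore vanishes on their join, which is the localizing subcategory they generate. This proves (c).
\end{proof}

\section{The kernel of $f^!$}

\begin{para}\label{r:setup}
In this section and the next we assume that there are measurable cardinals $\lambda_0<\lambda_1<\cdots$. We fix a nonprincipal $\lambda_m$-complete ultrafilter $U_m$ on each $\lambda_m$.

Let $D_m=\lambda_m\times\{0,1\}$ be discrete, and let $\chi\colon D_m\to\{0,1\}\subset k$ be the second coordinate. Let $X_m$ be the one-point compactification of $D_m$. Let $Y_m$ be the disjoint union of the one-point compactifications of $\lambda_m\times\{0\}$ and $\lambda_m\times\{1\}$. We consider the surjection of profinite sets
\[
f\colon Y=\prod_mY_m\longrightarrow X=\prod_mX_m .
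\]
Write $O_m$, $M_m$, $O$, $M$ for the rings of locally constant $k$-valued functions on $X_m$, $Y_m$, $X$, $Y$. All modules over these rings are flat. Global sections identify $D(X)$ with $D(O)$ and $f_!$ with restriction of scalars. So $f^!=\RHom_O(M,-)$, and its kernel is
\[
\cK=\Loc(M)^\perp\subset D(O).
\]
This category is closed under products, and it is well generated by \ref{r:loc}.

A \textbf{pointed module} is a module with a distinguished element $z$. The tensor product of a family of pointed modules is the colimit of the finite tensor products along these elements. For example $O=\bigotimes_kO_m$ and $M=\bigotimes_kM_m$. Define $M_{<0}=O$ and $M_{<m+1}=M_{<m}\otimes_{O_m}M_m$. Then $M=\varinjlim M_{<m}$.
\end{para}

\begin{para}\label{r:res}
For $x\in D_m$ let $e_x\in O_m$ be the characteristic function of $x$. The $O_m$-module $M_m$ is generated by $1$ and $\chi$, with relations $e_x\chi=\chi(x)e_x$. The module of relations is $\bigoplus_xe_xO_m$, which is projective. So for a module $N$ the complex $\RHom_{O_m}(M_m,N)$ is
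\[
N\oplus N\longrightarrow\prod_{x\in D_m}e_xN,\qquad
(z,y)\longmapsto(e_xy-\chi(x)e_xz)_x ,
\]
in degrees $0$ and $1$. Restriction to $O_m$ sends $(z,y)$ to $z$.
\end{para}

\begin{definition}\label{d:box}
Fix $m$ and an infinite cardinal $\kappa$. We consider transfinite sequences whose terms are pairs of distinct elements of $\kappa^+$. Those of length $\lambda_m$ are called \textbf{branches}. Let $V$ be the vector space with a basis consisting of $z$ and of symbols $v_{s,\alpha}$, where $s$ is a sequence of length $<\lambda_m$ and $\alpha<\kappa^+$. For a branch $\eta$ define $w_\eta\colon D_m\to V$ by
\[
w_\eta(i,0)=0,\qquad w_\eta(i,1)=z+v_{\eta|i,\alpha}-v_{\eta|i,\alpha'}
\quad\text{if }\eta(i)=(\alpha,\alpha').
\]
Let $B_{m,\kappa}$ be the space of functions $D_m\to V$ spanned by the constant function $z$, the finitely supported functions and all $w_\eta$. It is an $O_m$-module, pointed by $z$.

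A \textbf{test module} is a pointed $O$-module $A=\bigotimes_kA_m$, where each $A_m$ is the tensor product over $O_m$ of a family of modules $B_{m,\kappa}$. The family may be empty and $\kappa$ may vary. Tensor products of test modules over $O$ are test modules.
\end{definition}

\begin{lemma}\label{l:small}
Let $C\in D(O_m)$ with $|H^0C|\leq\kappa$. For every morphism $B_{m,\kappa}\to C$ there is a morphism $M_m\to C$ with the same restriction to $O_m$.
\end{lemma}

\begin{proof}
Let $g\colon B_{m,\kappa}\to H^0C$ be the induced map. Given $\eta|i$, the pigeonhole principle provides a pair $\eta(i)=(\alpha,\alpha')$ such that $g$ agrees on $e_{(i,1)}v_{\eta|i,\alpha}$ and $e_{(i,1)}v_{\eta|i,\alpha'}$. For the resulting branch we have $e_xg(w_\eta)=\chi(x)e_xg(z)$ for all $x$. By \ref{r:res} there is a map $M_m\to H^0C$ sending $1$ to $g(z)$. It lifts to $C$, since $M_m$ has projective dimension at most one.
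\end{proof}

\begin{lemma}\label{l:forms}
Let $A_m$ be as in \ref{d:box} and let $\Sigma\subset A_m$ have cardinality $<\lambda_m$. For all sufficiently large $i<\lambda_m$ there are linear forms $\ell_0,\ell_1\colon A_m\to k$ which agree on $\Sigma$ and satisfy
\[
\ell_\varepsilon(z)=1,\qquad \ell_\varepsilon(ra)=r(i,\varepsilon)\,\ell_\varepsilon(a)
\quad\text{for }r\in O_m,\ a\in A_m .
\]
\end{lemma}

\begin{proof}
If $A_m=O_m$, evaluate at $(i,\varepsilon)$. Otherwise write the elements of $\Sigma$ as linear combinations of tensors of the spanning functions of \ref{d:box}. Fewer than $\lambda_m$ functions other than $z$ occur, and $\lambda_m$ is regular. So for all large $i$ the finitely supported ones vanish at $(i,0)$ and $(i,1)$, and the branches occurring in any one factor have distinct restrictions to $i$.

On each factor $B_{m,\kappa}$ let $\ell_0$ be the coefficient of $z$ in the value at $(i,0)$. Let $\ell_1$ be the value at $(i,1)$, followed by the following form on $V$. It sends $z$ to $1$. For each branch $\eta$ occurring in this factor, with $\eta(i)=(\alpha,\alpha')$, it sends $v_{\eta|i,\alpha'}$ to $1$. It kills the other basis vectors.

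Both $\ell_0$ and $\ell_1$ send $z$ to $1$ and kill all other occurring functions. Their tensor products over all factors have the required properties.
\end{proof}

\begin{proposition}\label{p:orth}
For every $C\in\cK$ there is a test module $A$ with $\RHom_O(A,C)=0$.
\end{proposition}

\begin{proof}
We first find a test module $A$ such that evaluation at $z$ gives the zero map $\Hom(A,C[j])\to H^jC$ for all $j$.

Define test modules $A^\xi$ for all ordinals $\xi$. Put $A^0=O$, take colimits at limit ordinals, and put
\[
A^{\xi+1}=A^\xi\otimes_O\Big(\bigotimes_{m}B_{m,\kappa}\Big).
\]
Here the inner product is over $k$, and $\kappa$ is the least infinite cardinal which bounds the cardinalities of all groups $\Hom(M_{<m}\otimes_OA^\xi,C[j])$. Let
\[
E^\xi_{m,j}\subset\Hom(M_{<m},C[j])
\]
be the image of this group under restriction. These subgroups decrease with $\xi$. So there is a least $\xi$ with $E^\xi_{m,j}=E^{\xi+1}_{m,j}$ for all $m$ and $j$.

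Apply \ref{l:small} to the complex $\RHom_O(M_{<m}\otimes_OA^\xi,C[j])$. By adjunction it shows that every element of $E^{\xi+1}_{m,j}$ is the restriction of an element of $E^\xi_{m+1,j}$. Hence every element of $E^\xi_{0,j}$ extends to an element of $\varprojlim_m\Hom(M_{<m},C[j])$. By \ref{r:milnor} this limit is a quotient of $\Hom(M,C[j])=0$. So $E^\xi_{0,j}=0$, and $A^\xi$ has the desired property.

For every test module $A'$ the complex $\RHom_O(A',C)$ again lies in $\cK$. Applying the first step to it, we find a test module $A''$ such that $A'\to A'\otimes_OA''$ induces zero on all groups $\Hom(-,C[j])$. Repeat this countably often and let $A$ be the colimit. Then $\RHom_O(A,C)=0$ by \ref{r:milnor}.
\end{proof}

\begin{proposition}\label{p:nonzero}
Every test module $A$ admits a nonzero morphism to an object of $\cK$.
\end{proposition}

\begin{para}
This is the only place where measurability is used.
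\end{para}

\begin{proof}
For an $O$-module $N$ let $\cU_mN$ be the ultraproduct along $U_m$ of the modules $e_{(i,0)}N\oplus e_{(i,1)}N$. Let $P_mN$ be the cokernel of the map $N\to\cU_mN$ given by $y\mapsto(e_xy)_x$. Define a natural map
\[
\nu_m\colon N\to P_mN,\qquad y\mapsto(\chi(x)e_xy)_x .
\]
The functor $\cU_m$ is exact. Since $U_m$ is countably complete, $\cU_m$ and hence $P_m$ commute with colimits of sequences. By \ref{r:res} the composition
\begin{equation}\label{e:null}
\RHom_{O_m}(M_m,N)\to N\xrightarrow{\nu_m}P_mN
\end{equation}
is null-homotopic. A homotopy is, up to sign, the projection $\prod_xe_xN\to P_mN$.

Put
\[
C_m=\varinjlim_nP_mP_{m+1}\cdots P_nA ,
\]
with transition maps induced by $\nu_{n+1}\colon A\to P_{n+1}A$. Then $C_m=P_mC_{m+1}$. The maps $\nu_m\colon C_{m+1}\to C_m$ form a tower. By naturality they are compatible with the canonical maps $A\to C_m$, so we obtain a morphism $A\to C=\holim C_m$. We have
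\[
\RHom_O(M,C)\cong\holim_m\RHom_O(M_{<m},C_m).
\]
The transition maps on the right arise by applying $\RHom_O(M_{<m},-)$ to \eqref{e:null} with $N=C_{m+1}$. They vanish, and therefore $C\in\cK$.

It remains to show that $z$ has nonzero image in $C_0$. Suppose that its image in $P_0\cdots P_nA$ is zero. This module is the quotient of $\cU_0\cdots\cU_nA$ by the images of the $n+1$ modules obtained by omitting one $\cU_j$. For $x=(x_0,\dots,x_n)\in D_0\times\dots\times D_n$ write $e_x=e_{x_0}\cdots e_{x_n}$. Our assumption yields elements $h_j(x)\in A$, with $h_j(x)$ independent of $x_j$, such that
\begin{equation}\tag{$*_n$}
\chi(x_0)\cdots\chi(x_n)\,e_xz=\sum_{j=0}^ne_xh_j(x)
\end{equation}
holds in the iterated ultraproduct.

There are fewer than $\lambda_j$ tuples $(x_0,\dots,x_{j-1})$, and $U_j$ is $\lambda_j$-complete. So there are sets $W_j\in U_j$ such that $(*_n)$ holds whenever $x_j\in W_j\times\{0,1\}$ for all $j$. To each factor $A_m$ with $m>n$ apply a linear form with value $1$ on $z$. We may thus regard $(*_n)$ as a family of equations in $A_0\otimes_k\dots\otimes_kA_n$.

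The function $h_n$ takes fewer than $\lambda_n$ values. They lie in $A_0\otimes\dots\otimes A_{n-1}\otimes\operatorname{span}(\Sigma)$ for some $\Sigma\subset A_n$ of cardinality $<\lambda_n$. The set $W_n$ is unbounded, so we can choose $i\in W_n$ and $\ell_0,\ell_1$ as in \ref{l:forms}. Apply $\operatorname{id}\otimes\ell_1$ to $(*_n)$ at $x_n=(i,1)$, apply $\operatorname{id}\otimes\ell_0$ to it at $x_n=(i,0)$, and subtract. The terms with $h_n$ cancel. What remains is a family of equations of the form $(*_{n-1})$. After $n+1$ such steps we arrive at $1=0$ in $k$, a contradiction.
\end{proof}

\section{Representability and adjoints}

\begin{theorem}[\textbf{Failure of Brown representability for the dual}]\label{t:brown}
Assume that there are infinitely many measurable cardinals. Let $f\colon Y\to X$ be the map of \ref{r:setup}. The well generated category $\cK=\ker f^!$ has the following properties.
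\begin{enumerate}
\item[(a)] For every set $\mathcal C$ of objects there is an object $N\neq0$ with $\Hom(N,C[j])=0$ for all $C\in\mathcal C$ and all $j$.
\item[(b)] Some product-preserving homological functor from $\cK$ to abelian groups is not of the form $\Hom(N,-)$.
\item[(c)] Some product-preserving triangulated functor $\cK\to D(k)$ has no left adjoint.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Apply \ref{p:orth} to the product of the objects in $\mathcal C$. Let $N$ be the reflection in $\cK$ of the resulting test module, see \ref{r:loc}. It is nonzero by \ref{p:nonzero}.

(b) and (c). For an ordinal $\alpha$ let $C^\alpha$ be the product of all complexes in $\cK$ of set-theoretic rank $<\alpha$. Let $A(\alpha)$ be the test module attached to $C^\alpha$ in \ref{p:orth}; its construction involves no choices. For each $C\in\cK$ we have $\RHom_O(A(\alpha),C)=0$ for all large $\alpha$. Therefore
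\[
\Phi(C)=\prod_\alpha\RHom_O(A(\alpha),C)
\]
defines a triangulated functor $\cK\to D(k)$. It preserves products, because on any set of objects only a set of factors contributes.

Suppose that $H^0\Phi\cong\Hom(N,-)$ with $N\in\cK$. For each $\alpha$ this functor surjects onto the functor $\Hom(A(\alpha),-)$, which is nonzero on $\cK$ by \ref{p:nonzero}. By the Yoneda lemma the surjection is a nonzero element of $\Hom(A(\alpha),N)$. This is impossible for large $\alpha$, which proves (b). If $\Phi$ had a left adjoint, its value on $k$ would represent $H^0\Phi$. This proves (c).
\end{proof}

\section{Reminders from triangulated categories}\label{s:remcat}

\begin{para}\label{r:loc}
The derived category of a Grothendieck category is well generated \cite{Nman}. Let $\cT$ be well generated and let $\cL$ be a localizing subcategory generated by a set. Write $\cL^\perp$ for the subcategory of objects receiving no nonzero morphism from $\cL$. Every object $C$ fits into a triangle $C'\to C\to C''$ with $C'\in\cL$ and $C''\in\cL^\perp$. The reflection $C\mapsto C''$ is left adjoint to the inclusion, and $\cL^\perp\simeq\cT/\cL$ is well generated \cite{Nbook}. It follows that $\cL$ is the intersection of the classes ${}^\perp C$ with $C\in\cL^\perp$.
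\end{para}

\begin{para}\label{r:milnor}
For a sequence of modules $N_0\to N_1\to\cdots$ with colimit $N$ and a complex $C$ there is the Milnor exact sequence
\[
0\to{\varprojlim}^1\Hom(N_i,C[-1])\to\Hom(N,C)\to\varprojlim\Hom(N_i,C)\to0 .
\]
A tower of complexes of modules whose transition maps vanish on cohomology has zero homotopy limit.
\end{para}

\begin{lemma}[\textbf{Ghost lemma}]\label{l:ghost}
Suppose that all objects of a Grothendieck category have injective dimension $\leq d$. In its derived category, a composition of $d+1$ morphisms which vanish on cohomology is zero.
\end{lemma}

\begin{proof}
Let $J$ be a complex of injectives with zero differential. It is the product of its terms, so $\Hom(C,J)=\prod_i\Hom(H^iC,J^i)$. Suppose that all $H^iC$ have injective dimension $\leq e$. We show by induction on $e$ that any morphism to $C$ is killed by precomposing with $e+1$ morphisms which vanish on cohomology.

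For $e=0$ the complex $C$ is isomorphic to some $J$ as above. For $e>0$ choose a triangle $C'\to C\to J$ with $C\to J$ injective on cohomology. After one precomposition our morphism lifts to $C'$, and induction applies to $C'$.
\end{proof}

\section{Reminders from topology}\label{s:remtop}

\begin{para}\label{r:dim}
Let $X$ be separable metrizable of dimension $\leq n$. Then so is every subspace, and sheaf cohomology on it vanishes in degrees $>n$; see \cite{En} and \cite[II.5.13]{Go}. The subsheaves of the generators $k_U$ are the $k_V$ with $V\subset U$ open, and $\operatorname{Ext}^i(k_U/k_V,-)=0$ for $i>n+1$. By Baer's criterion every sheaf of $k$-vector spaces has injective dimension $\leq n+1$.

Given an open covering of $X$, there is a countable locally finite open covering $(W_i)$ whose closures refine it and whose boundaries have dimension $<n$. The closed set $B=\bigcup\partial W_i$ has dimension $<n$ by the sum theorem. The closed sets $C_i=\overline{W_i}\setminus\bigcup_{l<i}W_l$ cover $X$ and are disjoint outside $B$.
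\end{para}

\begin{para}\label{r:shv}
For a compact Hausdorff space $X$ let $\Shv(X)$ be the $\infty$-category of sheaves with values in $D(k)$, without hypercompletion. Inverse images are symmetric monoidal. Direct images between such spaces, in particular $\Gamma(X;-)$, preserve colimits. For a closed embedding $i$ we have $i^*i_*\cong\operatorname{id}$. See \cite[7.3]{HTT} and \cite{Vo}.

The commutative algebra $R=\Gamma(X;k)$ is the endomorphism algebra of the unit. So $F=-\otimes_Rk_X$ is a symmetric monoidal colimit-preserving functor from $R$-modules to $\Shv(X)$. The unit $\operatorname{id}\to\Gamma\circ F$ is an isomorphism on $R$. Both sides preserve colimits, so it is an isomorphism on all modules.
\end{para}

\begin{lemma}\label{l:realize}
Let $R_0\subset R_1\subset\cdots$ be finite-dimensional evenly graded commutative $\DQ$-algebras, each spanned by $1$ and elements of degree $\geq4$. There is a compact metrizable space $X$ such that $\Gamma(X;\DQ)$ is equivalent, as a commutative algebra in $D(\DQ)$, to $\bigcup R_n$ with zero differential.
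\end{lemma}

\begin{proof}
Sullivan's realization \cite{BG} gives a tower of $3$-connected rational spaces $Z_0\leftarrow Z_1\leftarrow\cdots$ whose rational cochain algebras form the given sequence. We construct a tower of finite $3$-connected complexes $X_n$ with rational equivalences $X_n\to Z_n$ which are compatible up to homotopy.

Let $P$ be the homotopy pullback $X_n\times_{Z_n}Z_{n+1}$, or $Z_0$ at the start. It is simply connected and rationally equivalent to $Z_{n+1}$, respectively $Z_0$. Its reduced rational homology is finite-dimensional and lies in degrees $\geq4$. By the rational Hurewicz theorem we can build, from a point and finitely many cells of dimension $\geq4$, a complex with a rational equivalence to $P$. This is the next term of the tower.

Put $X=\varprojlim X_n$. By continuity of sheaf cohomology, $\Gamma(X;\DQ)$ is the colimit of the $\Gamma(X_n;\DQ)\simeq R_n$.
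\end{proof}

\end{document}
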